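# Rigidity of the difference Fourier transform: automorphisms and Morita equivalences of double affine Hecke algebras

Claude

*Autonomous unpublished manuscript*

## Introduction

Cherednik's proof [C2] of Macdonald's duality and evaluation conjectures uses two kinds of symmetry of the double affine Hecke algebra. The Fourier transform and the Gaussian generate an action of the modular group, and the shift operators connect the parameters $t$ and $qt$. We prove that, apart from a few elementary ones, there are no other symmetries.

For every reduced irreducible root system we find all automorphisms of the spherical algebra, solve its isomorphism problem, and show that it has no proper embedding into itself. For the full algebra, away from resonant values of $t$, we compute the Picard group and the group of outer automorphisms. For generic parameters we classify the algebras up to Morita equivalence.

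No filtration, grading or subalgebra is assumed to be preserved. So the abstract spherical algebra determines the root system, and it determines the subalgebra of multiplication operators up to the modular group. This is special to the difference theory. In the rational theory every invariant polynomial $f(x)$ gives an automorphism $\exp(\operatorname{ad}f)$.

The main step is to describe the discrete valuations of the skew field of fractions. They all turn out to be monomial. Each of them determines a binary quadratic form, on which the modular group acts in the usual way. Reducing a degenerate form brings any isomorphism to one that preserves the multiplication operators. The rest is a comparison of zeros and poles of difference operators.

*The rigidity theorem.* Let $R\subset\mathbf R^n$ be a reduced irreducible root system with Weyl group $W$, Dynkin diagram $\Gamma$, root lattice $Q$ and weight lattice $P$. We take $(\alpha,\alpha)=2$ for short roots, put $\nu_\alpha=(\alpha,\alpha)/2$, and define $m$ by $(P,P)=\frac1m\mathbf Z$. The parameters are nonzero complex numbers $q^{1/m}$ and $t_\nu$, one $t_\nu$ for each root length. We write $q_\nu=q^\nu$, $q_\alpha=q_{\nu_\alpha}$, $t_\alpha=t_{\nu_\alpha}$. An equality $q'=q^{\pm1}$ always includes the $m$-th roots.

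Let $H=H(R,q,t)$ be the double affine Hecke algebra. We assume that

$$q\ \text{ is not a root of unity},\qquad \sum_{w\in W}\prod_\nu t_\nu^{\,l_\nu(w)}\ne0, \tag{0.1}$$

where $l_\nu$ are the partial lengths. The second condition says that the finite Hecke algebra has a symmetrizing idempotent $e$. The *spherical algebra* is $A=eHe$. Primes refer to a second triple $(R',q',t')$ satisfying (0.1). We call $t$ *nonresonant* if $t_\nu^2\notin q_\nu^{\mathbf Z}$ for all $\nu$.

Put
$$Z=\operatorname{Hom}(P/Q,\mathbf C^*),\qquad G_0=(Z\times Z)\rtimes\operatorname{Aut}\Gamma .$$
This finite group acts on $H$ and $A$, and so do Cherednik's automorphisms $\tau_\pm$ (see Section 1). All homomorphisms and equivalences are $\mathbf C$-linear.

**Main Theorem.**

*(i) The algebras $A$ and $A'$ are isomorphic if and only if $R\cong R'$ and, after possibly replacing $(q',t')$ by $(q'^{-1},t'^{-1})$,*
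$$q'=q,\qquad t'_\nu\in\{t_\nu,\ q_\nu/t_\nu\}\ \text{ for all }\nu .$$

*(ii) Every injective homomorphism $A(R,q,t)\to A(R,q,t')$ is bijective.*

*(iii) The group $\operatorname{Aut}A$ is generated by $G_0$ and $\tau_\pm$, and there is an exact sequence*
$$1\to G_0\to\operatorname{Aut}A\to PSL_2(\mathbf Z)\to1 .$$

*(iv) If $t$ is nonresonant, then $\operatorname{Out}H=\operatorname{Pic}H\cong\operatorname{Aut}A$.*

*(v) Let $t,t'$ be nonresonant. If $H$ and $H'$ are Morita equivalent, then $R\cong R'$ and, after possibly inverting $(q',t')$,*
$$q'=q,\qquad t'_\nu\in t_\nu^{\pm1}q_\nu^{\mathbf Z}\ \text{ for all }\nu .$$
*The converse holds when $q$ and the $t_\nu$ are multiplicatively independent.*

The symmetries in the theorem are known: see [C1, C2, M2], and [IS] for the modular action on other versions of $H$. What is new is that the list is complete. I know of no earlier result of this kind for double affine Hecke algebras of rank greater than one.

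In rank one, at $q=1$, the spherical algebra is the coordinate ring of a cubic surface [O], and the automorphisms of such surfaces were found by Èl'-Huti [E]. Terwilliger [T] showed that $PSL_2(\mathbf Z)$ acts faithfully on the universal Askey–Wilson algebra. The closest predecessor of (i) and (v) is the classification of rational Cherednik algebras of type $A$ with transcendental parameter by Berest, Etingof and Ginzburg [BEG]. Analogues of (iv) are known for the first Weyl algebra [S] and for the two-dimensional quantum torus [BRT]. Richard [R] proved an analogue of (ii) for quantum tori.

Several ideas come from elsewhere. Valuations of quantum tori were studied by Artamonov [A], and related invariants of modules by Brookes and Groves [BG]. Marché and Simon [MS] used valuations to find the automorphisms of $SL_2$-character varieties. The first step of our Key Lemma is a slope argument of Dieudonné–Manin type. The growth argument in Section 4 is due to Borho and Kraft [BK], and the bimodule decomposition used there is familiar from Galois orders [FO]. Lemma 1.1 is the easy half of the residue description of Hecke algebras in [GKV]; see [G] for the non-reduced case of that description.

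We do not treat roots of unity, non-reduced root systems, or $\operatorname{Pic}H$ for resonant $t$. Nor do we decide which of the Morita equivalent algebras in (v) are isomorphic. As to notation, our $R$ and $P$ are the $R^\vee$ and $B$ of [C2].

## 1. Double affine Hecke algebras

Let $\mathbf C[X]$ be the group algebra of $P$, with basis $\{X_b\}$. It is the coordinate ring of a torus $\mathbf T$. Put
$$E=\mathbf C(X),\qquad C=\mathbf C[X]^W,\qquad F=E^W .$$
The *translations* $D_b$, $b\in P$, act by $D_b(X_c)=q^{-(b,c)}X_c$. The group $\hat W=W\ltimes\{D_b\}$ acts faithfully on $E$. We regard
$$\mathcal D=\bigoplus_{b\in P}E\,D_b\ \subset\ \mathcal E=\bigoplus_{\hat w\in\hat W}E\,\hat w$$
as algebras of operators on $E$.

For an affine root $\tilde\alpha=[\alpha,j]$, with $\alpha\in R$ and $j\in\mathbf Z$, let $X_{\tilde\alpha}=q_\alpha^jX_\alpha$. This root is positive if $j>0$, or if $j=0$ and $\alpha>0$. The simple affine roots are $\alpha_1,\dots,\alpha_n$ and $\alpha_0=[-\theta,1]$, where $\theta$ is the highest short root. The reflections $s_0,\dots,s_n$ generate $W\ltimes Q$, and $\Pi$ denotes the group of elements of $\hat W$ of length zero.

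Set $\Lambda(\hat w)=\{\tilde\alpha>0:\hat w^{-1}\tilde\alpha<0\}$. Every $[\alpha,j]\in\Lambda(D_b)$ has $(b,\alpha)<0$. For $b$ in the set $P_-$ of antidominant weights,
$$\Lambda(D_b)=\{[\alpha,j]:\ \alpha>0,\ 0\le j<-(b,\alpha^\vee)\}. \tag{1.1}$$

The algebra $H\subset\mathcal E$ is generated by $\mathbf C[X]$, $\Pi$ and
$$T_i=t_i^{-1/2}\,\frac{1-t_iX_{\alpha_i}}{1-X_{\alpha_i}}\,s_i+\frac{t_i^{1/2}-t_i^{-1/2}}{1-X_{\alpha_i}},\qquad 0\le i\le n. \tag{1.2}$$
This definition makes sense for all nonzero $t_\nu$. We fix square roots of $t_\nu$ and of $q^{1/m}$.

We quote four facts. They amount to identities over the ring of Laurent polynomials in the parameters, with the sum in (0.1) inverted when an idempotent occurs. So they hold for our numerical values.

**(a)** [C2, Definition 1.1, Theorems 1.2, 2.1; C3, Chapter 3]. The algebra $H$ preserves $\mathbf C[X]$ and has the usual presentation by generators and relations. The elements $T_{\hat w}$ form a basis of $H$ as a left and as a right $\mathbf C[X]$-module. There are commuting elements $Y_b$, $b\in P$, which are products of the $T_i^{\pm1}$ and elements of $\Pi$.

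**(b)** [C2, Theorems 1.2, 4.3]. There is an anti-involution $\varphi$ of $H$ that fixes $T_1,\dots,T_n$ and sends $X_b$ to $Y_b^{-1}$. Conjugation by the Gaussian,
$$\tau_+:\quad X_b\mapsto X_b,\qquad w\mapsto w,\qquad D_b\mapsto q^{-(b,b)/2}X_bD_b,$$
preserves $H$. The automorphism $\tau_-=\varphi\tau_+\varphi$ fixes the $Y_b$, and $\tau_-\tau_+^{-1}\tau_-(Y_b)=X_b^{-1}$.

It follows that $\tau_+^{-1}(Y_b)=\tau_-^{-1}(X_b^{-1})$, that is,
$$\varphi\big(\tau_+^{-1}(Y_b)\big)=\tau_+^{-1}(Y_b). \tag{1.3}$$

**(c)** [C2, Theorem 2.3, Proposition 2.5]. Let $m_b$ be the orbit sum of $b$. Then $m_b(Y)$ commutes with $T_1,\dots,T_n$. It acts on $C$ as a difference operator
$$L_b=\sum_{c\in Wb}f_cD_c+\cdots,\qquad f_c=\prod_{\alpha\in R}\ \prod_{0\le j<-(c,\alpha^\vee)}t_\alpha^{-1/2}\,\frac{1-t_\alpha q_\alpha^jX_\alpha}{1-q_\alpha^jX_\alpha}. \tag{1.4}$$
The omitted terms involve $D_c$ with $c$ in the convex hull of $Wb$ but not in $Wb$.

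**(d)** [C1; M2, §§5.7–5.8]. Let $v$ be a set of root lengths. Define $t^v$ and $tq_v$ by replacing $t_\nu$, for $\nu\in v$, by $t_\nu^{-1}$ and $q_\nu t_\nu$ respectively. Changing the sign of those $T_i$ for which $\nu_{\alpha_i}\in v$ gives an isomorphism
$$\iota_v:H(R,q,t)\to H(R,q,t^v).$$
Suppose that $t^v$ satisfies (0.1). Put $e_v=\iota_v^{-1}(e)$ and $\mathcal X_v=\prod_{\alpha>0,\ \nu_\alpha\in v}X_{-\alpha/2}(1-t_\alpha X_\alpha)$. Then
$$e_v\mathbf C[X]=\mathcal X_vC,\qquad m_b(Y)(\mathcal X_vf)=\mathcal X_v\,L_b^{tq_v}(f)\quad(f\in C). \tag{1.5}$$

The elementary symmetries are the following. An element $(z,\zeta)\in Z\times Z$ acts by $X_b\mapsto z(b)X_b$ and $D_b\mapsto\zeta(b)D_b$, fixing $W$. Isomorphisms of Dynkin diagrams act by transport of structure. This defines the action of $G_0$. Conjugation by $X_b\mapsto X_{-b}$ gives an isomorphism
$$\eta:H(R,q,t)\to H(R,q^{-1},t^{-1}),\qquad T_i\mapsto T_i^{-1}.$$
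The maps $\varphi$, $\tau_\pm$, $\eta$ and the group $G_0$ all preserve $e$.

**Lemma 1.1.** *The coefficient of $\hat w$ in any element of $H$ equals $\prod_{\tilde\alpha\in\Lambda(\hat w)}(1-t_\alpha X_{\tilde\alpha})$ times a function whose denominator is a product of binomials $1-X_{\tilde\beta}$.*

*Proof.* Expand $T_{i_1}\cdots T_{i_l}\pi$ by (1.2). Each term corresponds to a subword, with partial products $1=\hat w_0,\hat w_1,\dots,\hat w_l$. Suppose $\hat w_l\pi=\hat w$ and $\tilde\alpha\in\Lambda(\hat w)$. At the first $k$ with $\hat w_k^{-1}\tilde\alpha<0$ we have $\hat w_k=\hat w_{k-1}s_{i_k}$ and $\tilde\alpha=\hat w_{k-1}\alpha_{i_k}$. That step contributes the factor $1-t_\alpha X_{\tilde\alpha}$. ∎

By (1.2), the intertwiners $\Phi_i=(1-t_iX_{\alpha_i})s_i$ belong to $H$. So $H$ contains a nonzero multiple of every $\hat w$, and $\mathcal E=FH=HF$. The ring $\mathcal E$ is simple and Noetherian. Hence $H$ is a prime Goldie ring, and it has the same simple Artinian quotient ring $\mathcal Q$ as $\mathcal E$.

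Call an ideal of $C$ or of $\mathbf C[X]$ *large* if its zero set has codimension at least two (or is empty). Both rings are normal, which gives the following principle.

**(R)** *If $M$ is a projective submodule of a torsion-free module, and $Ix\subset M$ for a large ideal $I$, then $x\in M$.*

The algebra $H$ is free over $C$, and $C$ commutes with $e$. So $A$ is a projective left $C$-module.

## 2. Difference operators

The field embeddings $D_b:F\to E$ are distinct. Hence every element of $\mathcal E$ agrees on $C$ with a unique element of $\mathcal D$. If it preserves $C$, this element is $W$-invariant. Since $e\mathbf C[X]=C$, we obtain an embedding $A\subset\mathcal D^W$, whose image contains $C$ and all $L_b$.

Write $a=\sum a_bD_b$. Let $A_r$ consist of the $a\in A$ with $a_b=0$ for $|b|>r$, and define $A_{<r}$ similarly. Let $W_b$ be the stabilizer of $b$.

**Lemma 2.1.** *If $a\in A_r$ and $|b|=r$, then $a_b\in f_b\,\mathbf C[X]^{W_b}$. In particular $A_0=C$, and $A_r$ is finitely generated over $C$ on either side.*

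*Proof.* Let $\pi_c$ be the shortest element of $D_cW$. By (a), $a=\sum_c g_cT_{\pi_c}e$ with $g_c\in\mathbf C[X]$. On $C$, the operator $T_{\pi_c}$ is a nonzero multiple of $D_c$ plus terms $D_{c'}$ with $\pi_{c'}<\pi_c$ in the Bruhat order. Such $c'$ lie in the convex hull of $Wc$ [M2, Chapter 2]. So either $|c'|<|c|$ or $c'\in Wc$.

Among the $c$ with $g_c\ne0$, choose one with $|c|$ maximal and, subject to this, with $\pi_c$ longest. Then $a_c\ne0$. Hence $g_c=0$ for $|c|>r$.

Now let $b\in P_-$ and $|b|=r$. The element $\pi_b=D_b$ is the longest of the $\pi_c$ with $c\in Wb$. Therefore only $c=b$ contributes to $a_b$, and $a_b=g_bf_b$ by (1.1). The first claim follows from $W$-invariance. The other two follow by induction on $r$. ∎

**Lemma 2.2.** *The $C$-module $\mathbf C[X]^{W_b}/\big(C\cdot D_b(C)\big)$ is annihilated by a large ideal.*

*Proof.* Call $x\in\mathbf T$ *good* if its stabilizer in $\hat W$ is trivial, or is generated by an involution whose linear part is a reflection. A point that is not good is fixed by a nontrivial element whose linear part is not a reflection. Such points lie in countably many subvarieties of codimension at least two. So every divisor contains good points.

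Put $c=-b$. The ring $C\cdot D_b(C)$ corresponds to the finite map
$$\mathbf T/W_b\to(\mathbf T/W)^2,\qquad x\mapsto(Wx,\,WD_cx).$$
By Nakayama's lemma, it suffices to show that this map is unramified and injective on good points.

The first component is étale unless $x$ is fixed by a reflection $s\in W\setminus W_b$. In that case the stabilizer of $D_cx$ is generated by $D_{c-sc}s\notin W$, so the second component is étale.

Suppose that $x'=wx$ and $D_cx'=w'D_cx$. Then $g=D_{w'^{-1}c-c}\,w'^{-1}w$ fixes $x$. If $g=1$, then $w=w'\in W_b$. Otherwise $w'^{-1}w=s_\alpha$ and $w'^{-1}c-c\in\mathbf R\alpha$. Since $|w'^{-1}c|=|c|$, there are two cases. If $w'^{-1}c=c$, then $s_\alpha x=x$ and $x'=w'x$ with $w'\in W_b$. If $w'^{-1}c=s_\alpha c$, then $w\in W_b$. In all cases $x'\in W_bx$. ∎

**Proposition 2.3.** *(i) $FA=\mathcal D^W$.*

*(ii) Let $M\subset\mathcal D^W$ be a $C$-subbimodule that is projective as a left $C$-module. Suppose that for each $b\in P_-$ there is $\ell_b\in M\cap A_{|b|}$ whose coefficient at $b$ is $f_b$ times a unit of $\mathbf C[X]$, and whose coefficients at the other $c\in P_-$ with $|c|=|b|$ vanish. Then $A\subset M$.*

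*Proof.* By Lemma 2.2, $F\cdot D_b(C)=E^{W_b}$. So the coefficients at $b$ of the elements of $FL_bC$ fill $E^{W_b}$, and (i) follows by induction on $|b|$.

For (ii), assume $A_{<r}\subset M$ and take $a\in A_r$. By Lemmas 2.1 and 2.2, there is a large ideal $I\subset C$ with
$$Ia\subset\sum_{|b|=r}C\ell_bC+A_{<r}\subset M .$$
Now apply (R). ∎

We also need two remarks on $\hat W$. Both use the absolute irreducibility of the reflection representation.

**Lemma 2.4.** *Let $\chi:E\to E'$ be an isomorphism with $\chi\hat W\chi^{-1}=\hat W'$. Then $q'=q^{\pm1}$, and*
$$\chi(X_c)=z(c)X_{\sigma c}$$
*for an isomorphism $\sigma:R\to R'$ and a character $z$ of $P$. If moreover $\chi W\chi^{-1}=W'$, then $z\in Z$.*

*Proof.* The translations are the elements of $\hat W$ with finitely many conjugates. So $\chi D_b\chi^{-1}=D_{\sigma'b}$ for an isomorphism $\sigma':P\to P'$.

The translations form a Zariski dense subgroup of $\mathbf T$. Hence a joint eigenfunction of them has no divisor, and is a multiple of a monomial. So $\chi$ has the stated form for a lattice isomorphism $\sigma$ with $\sigma W\sigma^{-1}=W'$. Such a $\sigma$ is a similitude. Since $(1-s_\alpha)P=\mathbf Z\alpha$, it maps $R$ onto $R'$, and so it is an isometry.

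The automorphism $\sigma^{-1}\sigma'$ of $P$ commutes with $W$, hence equals $\pm1$. This gives $q^{(b,c)}=q'^{\pm(b,c)}$. The last hypothesis makes $z$ invariant under $W$, hence trivial on $Q$. ∎

**Lemma 2.5.** *Suppose that an automorphism of $\mathcal D$ fixes $E$, commutes with $W$, and sends each $D_b$ to $\kappa_bD_b$ with $\kappa_b$ a unit of $\mathbf C[X]$. Then it equals $\zeta\tau_+^k$ for some $k\in\mathbf Z$ and some $\zeta$ in the second factor $Z$ of $G_0$.*

*Proof.* The exponent of the monomial $\kappa_b$ is additive and $W$-equivariant in $b$. So it equals $kb$ for an integer $k$. After we compose with $\tau_+^{-k}$, the $\kappa_b$ form a $W$-invariant character of $P$. ∎

## 3. Degrees and the modular group

The quantum torus $\mathcal T=\bigoplus\mathbf C\,X_cD_b$ is a simple Noetherian domain. Let $\mathcal K\supset\mathcal D$ be its skew field of fractions. A *degree* on a skew field is the negative of a nontrivial valuation that is trivial on $\mathbf C^*$ and takes values in a discrete subgroup of $\mathbf Q$.

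A nonzero pair $u=(u_1,u_2)$ of vectors of $P\otimes\mathbf Q$ grades $\mathcal T$ by
$$\deg_u(X_cD_b)=(c,u_1)+(b,u_2).$$
Taking the top component defines a degree $\deg_u$ on $\mathcal K$. On $\mathcal D$ we have
$$\deg_u\sum a_bD_b=\max_b\big(\deg_ua_b+(b,u_2)\big).$$
For $\gamma=(c,b)\in P\oplus P$, put
$$\|\gamma\|_u=\max_{w\in W}\big((wc,u_1)+(wb,u_2)\big)\ \ge0 .$$

**Lemma 3.1.** *For any set $U$ of pairs and any real $r$,*
$$\dim\{a\in A:\ \deg_ua\le r\ \text{ for all }u\in U\}\ \le\ \#\{\gamma:\ \|\gamma\|_u\le r\ \text{ for all }u\in U\}.$$

*Proof.* Filter the space on the left by the $A_s$. By Lemma 2.1, the map $a\mapsto(a_b/f_b)$, where $b\in P_-$ and $|b|=s$, embeds its graded pieces into sums of copies of $\mathbf C[X]$. We have $\deg_uf_b=0$ for all $u$ and $b$. So if $X_c$ occurs in $a_b/f_b$, then $W$-invariance of $a$ gives $\|(c,b)\|_u\le\deg_ua$. ∎

Fix $0\ne y\in P$, and put $\delta=\max(\deg_{(y,0)},\deg_{(0,y)})$. By the lemma,
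$$\dim\{a\in A:\ \delta(a)\le r\}=O(r^{2n}). \tag{3.1}$$
So the domain $A$ contains no free subalgebra of rank two, and is an Ore domain. Let $K\subset\mathcal K$ be its skew field of fractions.

The lemma also shows that nonzero elements of $A$ have nonnegative degrees, and that only constants have $\delta\le0$. Thus $A^\times=\mathbf C^*$.

By Proposition 2.3, $\mathcal D^W\subset K$. By Galois descent, $\mathcal D=E\mathcal D^W=\mathcal D^WE$. So $EK$ is a finite-dimensional right $K$-space stable under left multiplication by $\mathcal D$, and therefore equals $\mathcal K$. In particular, $\mathcal K$ has finite right dimension over $K$.

**Key Lemma 3.2.** *Let $L\subset\mathcal K$ be a skew subfield containing $\mathbf C$, over which $\mathcal K$ has finite right dimension. Then every degree $d$ on $L$ is the restriction of some $\deg_u$.*

*Proof.* Put $|x|=2^{d(x)}$, and let $\hat L$ be the completion of $L$. The $(\mathcal K,\hat L)$-bimodule $\mathcal K\otimes_L\hat L$ is finite-dimensional over $\hat L$. Let $N$ be a simple quotient of it, and let $\xi\neq0$ be the image of $1\otimes1$. Then
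$$x\xi=\xi x\quad\text{for }x\in L. \tag{3.2}$$
Nonzero elements of $\mathcal T$ act injectively on $N$. Hence a $\mathcal T$-stable $\hat L$-subspace is $\mathcal K$-stable, and so equals $0$ or $N$. We use ultrametric $\hat L$-norms on $N$ and on its subspaces. On each space all such norms are equivalent.

*Step 1. For every monomial $S=X_cD_b$ there are $r\in2^{\mathbf Q}$ and $0\ne\theta\in N$ such that $r^{-j}\|S^j\theta\|$ is bounded for $j\in\mathbf Z$.*

Regard $N$ as a right module over $\hat L[z]$, where the central variable $z$ acts as $S$. Take $\theta_0\ne0$. Let $p=z^k+\sum_{i<k}z^ia_i$ be the monic polynomial of least degree with $\theta_0p=0$. Since $S$ is invertible, $a_0\ne0$. Put $r=\max_i|a_i|^{1/(k-i)}$, and define a norm on $N_1=\theta_0\hat L[z]$ by
$$\Big\|\sum_{i<k}S^i\theta_0c_i\Big\|=\max_i r^i|c_i| .$$
Then $S$ has norm at most $r$ on $N_1$.

Moreover, $\|S^j\theta_0\|=r^j$ for all $j\ge0$. Indeed, write $z^j=ph+g$ with $\deg g<k$, so that $S^j\theta_0=\theta_0g$. Give $\hat L[z]$ the Gauss norm with $|z|=r$. Its associated graded ring is the domain $(\operatorname{gr}\hat L)[z]$. If $|g|<r^j$, then the leading form of $p$ divides $z^j$ in this domain. That is impossible, because this form has at least two terms.

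Choose $l>0$ and $\lambda\in\hat L$ with $|\lambda|=r^{-l}$, and put $\Theta(\theta)=S^l\theta\lambda$. Let $U$ be the unit ball of $N_1$, and let $\mathfrak m$ be the maximal ideal of the valuation ring of $\hat L$. The $\Theta^jU$ form a decreasing chain of closed submodules of $U$, and none of them lies in $U\mathfrak m$.

For each $i$, their images in the finite length module $U/U\mathfrak m^i$ stabilize. The stable images are nonzero and map onto one another. By completeness there is a nonzero $\theta\in\bigcap_j\Theta^jU$. Then $\Theta^j\theta\in U$ for all $j\in\mathbf Z$, which proves Step 1.

*Step 2. There are a rational pair $u$ and a norm on $N$ such that every monomial $S$ multiplies the norm by $2^{\deg_uS}$.*

For fixed $S$ and $r$, the vectors satisfying the bound of Step 1 form an $\hat L$-subspace. This subspace is $\mathcal T$-stable, since monomials commute up to scalars of absolute value one. Hence it is all of $N$.

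Apply this to the monomials corresponding to a basis of $P\oplus P$. The numbers $\log_2r$ define a pair $u$ for which the operator norms $2^{-\deg_uS}\|S\|$ are bounded uniformly over all monomials $S$. The required norm is $\sup_S2^{-\deg_uS}\|S\theta\|$.

*Step 3.* With this norm, $\operatorname{gr}N$ is a graded module over $\mathcal T$, graded by $\deg_u$. It carries a commuting action of the graded skew field $\operatorname{gr}\hat L$. It has finite rank over $\operatorname{gr}\hat L$, since independent homogeneous elements lift to independent elements.

The homogeneous $\mathcal T$-torsion elements of $\operatorname{gr}N$ span a subbimodule, which is finitely generated over $\operatorname{gr}\hat L$. By the Ore condition, one nonzero element of $\mathcal T$ kills all its generators, and so kills the whole subbimodule. Its annihilator is therefore a nonzero two-sided ideal. Since $\mathcal T$ is simple, the subbimodule is zero.

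It follows that $\|a\theta\|=2^{\deg_ua}\|\theta\|$ for all $a\in\mathcal T$, and hence for all $a\in\mathcal K$. Take $\theta=\xi$ and use (3.2). ∎

Attach to $u$ the binary quadratic form
$$\beta_u(r,s)=|ru_1+su_2|^2 .$$
By the Key Lemma, automorphisms and anti-automorphisms of $A$ permute the degrees $\deg_u|_K$.

**Proposition 3.3.** *The form $\beta_u$ depends only on $\deg_u|_K$. Composing a degree with $\tau_+$, $\varphi$ or $\tau_-$ changes its form $\beta(r,s)$ into, respectively,*
$$\beta(r+s,s),\qquad\beta(s,r),\qquad\beta(r,r+s).$$
*Composing with an element of $G_0$ does not change the form.*

*Proof.* Put $h(b,x)=\max_w(wb,x)$. The function $h(\cdot,x)$ determines the convex hull of $Wx$, and hence $|x|$.

All coefficients of $T_i^{\pm1}$ have nonpositive degree for every $u$. So the same holds for the coefficients of $L_b$. Also, $\deg_u\circ\,\tau_+^{\pm1}=\deg_{(u_1,\,u_2\pm u_1)}$. Using (1.4), we get
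$$\deg_um_b(X)=h(b,u_1),\quad\deg_uL_b=h(b,u_2),\quad\deg_u\tau_+^{-1}(L_b)=h(b,u_2-u_1). \tag{3.3}$$
These values determine $|u_1|$, $|u_2|$ and $|u_2-u_1|$, and therefore $\beta_u$.

The anti-involution $\varphi$ exchanges $m_b(X)$ with $L_{-b}$, and it fixes $\tau_+^{-1}(L_b)$ by (1.3). So it exchanges $|u_1|$ with $|u_2|$ and preserves $|u_2-u_1|$. This proves the formula for $\varphi$. The claims for $\tau_+$ and $G_0$ are immediate, and $\tau_-=\varphi\tau_+\varphi$. ∎

**Corollary 3.4.** *Let $\phi:K\to K'$ be a homomorphism such that $K'$ has finite right dimension over $\phi(K)$. Suppose that $\phi(C)x\subset A'$ for some $x\ne0$. After composing $\phi$ with an element of $\langle\tau_+,\tau_-\rangle$, we have*
$$\deg_{(0,y')}\circ\,\phi=\deg_{(0,y)}\quad\text{for some }y'\ne0 .$$

*Proof.* Apply the Key Lemma to $\phi(K)\subset\mathcal K'$. It gives $u$ with $\deg_u\circ\,\phi=\deg_{(0,y)}$. Then $\deg_u$ is bounded on the infinite-dimensional space $\phi(C)x$.

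If $u_1,u_2$ were linearly independent, then the orbit $W'u$ would span $\mathbf R^{2n'}$, by absolute irreducibility. Since this orbit has sum zero, the sets $\{\gamma:\|\gamma\|_u\le r\}$ would be finite. This contradicts Lemma 3.1.

So $\beta_u$ vanishes on a primitive integer vector. By Proposition 3.3, we can move this vector to $(1,0)$, which means $u_1=0$. ∎

## 4. Isomorphisms and embeddings

We now prove parts (i)–(iii) of the Main Theorem. Let $\phi:A\to A'$ be an isomorphism, or an injective homomorphism with $(R',q')=(R,q)$. In both cases it extends to $K\to K'$.

*Step 1: finite index.* We show that $K'$ has finite right dimension over $\phi(K)$. Only the case of an embedding needs proof.

By (1.4), the $L_b$ are left independent over $C$. So the products $f(X)g(Y)$, where $f$ and $g$ are monomials in the fundamental invariants, are linearly independent in $A$. Since $\delta$ is subadditive on products,
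$$\dim\{a\in\phi(A):\ \delta(a)\le r\}\ge c_1r^{2n}$$
for some $c_1>0$ and all large $r$.

Suppose that $N$ elements of $A'$ are right independent over $\phi(K)$. Then (3.1) gives $Nc_1(r-r_0)^{2n}\le c_2r^{2n}$ for large $r$, where $c_2$ does not depend on these elements. So $N\le c_2/c_1$. The space $A'\phi(K)$ is thus finite-dimensional over $\phi(K)$. It is stable under left multiplication by $A'$, so it equals $K'$.

*Step 2: the multiplication operators.* Apply Corollary 3.4 with $x=1$. The set $\{b:a_b\ne0\}$ is $W'$-stable for $a\in A'$. So $\deg_{(0,y')}a\le0$ holds exactly for $a\in C'$. Hence we may assume that $\phi(C)\subset C'$, with equality when $\phi$ is an isomorphism. By Proposition 2.3(i), $\phi$ maps $\mathcal D^W$ into $\mathcal D'^{\,W'}$.

*Step 3: the torus.* Let $E_b\subset\mathcal D^W$ consist of the operators supported on $Wb$. Taking the coefficient at $b$ identifies $E_b$ with $E^{W_b}$. The ring $F\otimes_{\mathbf C}F$ acts on it through
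$$\mu_b:\ f_1\otimes f_2\mapsto f_1D_b(f_2),$$
and $\mu_b$ maps onto $E^{W_b}$ by Lemma 2.2.

Take $b$ regular and $0\ne a\in E_b$. Choose $b'$ with $\phi(a)_{b'}\ne0$. Then $\mu_{b'}\circ(\phi\otimes\phi)$ kills $\ker\mu_b$. This gives a field embedding $\chi_b:E\to E'$ that extends $\phi|_F$ and satisfies $\chi_bD_b=D_{b'}\chi_b$ on $F$.

By integrality, $\chi_b$ maps Laurent polynomials to Laurent polynomials. So $\chi_b(X_c)=z(c)X_{\sigma c}$ with $\sigma$ injective. The embeddings $\chi_bD_b$ and $D_{b'}\chi_b$ agree on $F$, so they differ by an element of $W$. Comparing exponents shows that they are equal.

Fix one extension $\chi:E\to E'$ of $\phi|_F$. All extensions have the form $\chi w$. In particular, $W'\chi\subset\chi W$.

If $\phi$ is an isomorphism, then $n=n'$ and $|W|\le|W'|$. The same argument for $\phi^{-1}$ gives $|W|=|W'|$, so $\chi$ is bijective. Thus in both cases $\sigma$ has finite cokernel and $|W|=|W'|$, which gives $W'\chi=\chi W$.

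The $b$ for which $\chi D_b=D_{b'}\chi$ for some $b'$ now form a $W$-stable subgroup of $P$. It meets every regular orbit, so it is all of $P$. Write $b'=\sigma'b$. For an isomorphism, $\sigma'$ is bijective by symmetry. For an embedding with $(R',q')=(R,q)$, we have $(\sigma'b,\sigma c)=(b,c)$. Then $\det\sigma'\det\sigma=1$, and both maps are bijective.

Lemma 2.4 now applies, and gives $R\cong R'$, $q'=q^{\pm1}$ and $z\in Z$. Compose $\phi$ with $\eta$ if necessary, then with a diagram isomorphism and an element of the first factor $Z$. We obtain
$$R'=R,\qquad q'=q,\qquad\phi|_C=\mathrm{id}.$$

*Step 4: the gauge.* The $F$-bimodules $E_b$, $b\in P_-$, are simple. They are pairwise non-isomorphic: if $\ker\mu_b=\ker\mu_c$, then $wD_b=D_c$ on $F$ for some $w\in W$, and so $c=wb$. Hence
$$\phi\Big(\sum a_bD_b\Big)=\sum\kappa_ba_bD_b,\qquad\kappa_b\in E^*,\quad\kappa_{wb}=w(\kappa_b).$$
This formula defines an $E$-bimodule endomorphism of $\mathcal D$. It is multiplicative, because $\mathcal D=E\mathcal D^W=\mathcal D^WE$. In particular, $\kappa_bD_b(\kappa_{-b})=1$.

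Let $f'_b$ be the function (1.4) for $t'$. Lemma 2.1, applied to $\phi(L_b)$, shows that $g_b=\kappa_bf_b/f'_b$ is a Laurent polynomial for every $b$. For $b\in P_-$ we have, up to a unit of $\mathbf C[X]$,
$$g_b\,D_b(g_{-b})=\frac{f_bD_b(f_{-b})}{f'_bD_b(f'_{-b})}=\prod_{\tilde\alpha\in\Lambda(D_b)}\frac{(1-t_\alpha X_{\tilde\alpha})(1-q_\alpha t_\alpha^{-1}X_{\tilde\alpha})}{(1-t'_\alpha X_{\tilde\alpha})(1-q_\alpha t_\alpha'^{-1}X_{\tilde\alpha})}. \tag{4.1}$$
Factors belonging to different positive roots $\alpha$ are coprime. For each $\alpha$, the numerator and denominator have the same degree in $X_\alpha$. Since (4.1) is a Laurent polynomial, they coincide. So every $g_b$ is a unit.

Take $b$ regular and put $k=-(b,\alpha^\vee)$. Comparing factors in (4.1) gives, in the group ring $\mathbf Z[\mathbf C^*]$,
$$\big([t_\alpha]+[q_\alpha/t_\alpha]-[t'_\alpha]-[q_\alpha/t'_\alpha]\big)\big(1+[q_\alpha]+\dots+[q_\alpha]^{k-1}\big)=0 .$$
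The second factor is not a zero divisor, because $q$ has infinite order. Hence $t'_\alpha\in\{t_\alpha,q_\alpha/t_\alpha\}$. This proves the necessity in (i).

*Proof of (ii).* The bimodule $\phi(A)$ is projective over $C$, and it contains the elements $\phi(L_b)$. Their coefficients at $b$ are $g_bf'_b$, with $g_b$ a unit. By Proposition 2.3(ii), $A'\subset\phi(A)$. ∎

*Proof of (iii).* If $t'=t$, then the $\kappa_b=g_b$ are units, and Lemma 2.5 applies. So Steps 3 and 4 show that
$$\text{an automorphism preserving $C$ belongs to $G_0\tau_+^k$ for some $k$.} \tag{4.2}$$
Together with Step 2, this shows that $G_0$ and $\tau_\pm$ generate $\operatorname{Aut}A$.

By Proposition 3.3, every automorphism therefore acts on the forms $\beta_u$ through an element of $SL_2(\mathbf Z)$. This element is unique up to sign, because the $\beta_u$ span the space of binary quadratic forms. We get a surjection $\operatorname{Aut}A\to PSL_2(\mathbf Z)$.

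An element of the kernel preserves the set of degrees with $u_1=0$, and hence preserves $C$. By (4.2), it lies in $G_0$. Finally, $G_0$ acts faithfully, as one sees on the elements $m_b(X)$ and $L_b$. ∎

*End of the proof of (i).* In view of $\eta$, it remains to treat the case where $t'_\nu=q_\nu/t_\nu$ for $\nu\in v$ and $t'_\nu=t_\nu$ otherwise. Apply (d) to $\bar H=H(R,q,(t')^v)$, noting that $(t')^vq_v=t$.

The algebra $M=\mathcal X_v^{-1}e_v\bar He_v\mathcal X_v$ acts faithfully on $C$. So it is a subalgebra of $\mathcal D^W$ isomorphic to $A(R,q,t')$. It contains $C$ and is projective over $C$. By (1.5), it contains the operators $L_b$ for the parameter $t$. By Proposition 2.3(ii), $A(R,q,t)\subset M$. By part (ii), this inclusion is an equality. ∎

As an application, the anti-involution behind the duality theorem of [C2] is essentially unique.

**Corollary 4.1.** *Every anti-automorphism of $A$ that exchanges $\mathbf C[X]^W$ and $\mathbf C[Y]^W$ belongs to $G_0\varphi$.*

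*Proof.* Its product with $\varphi$ preserves both subalgebras, so it lies in $G_0\tau_+^k$ by (4.2). The group $G_0$ preserves $\mathbf C[Y]^W$, hence so does $\tau_+^k$. By (3.3), $\deg_{(y,0)}\le0$ on $\mathbf C[Y]^W$, while $\deg_{(y,0)}\tau_+^k(L_b)=h(b,ky)$. So $k=0$. ∎

## 5. Morita equivalences

In this section the parameters are nonresonant. We use two standard facts on prime Goldie rings [MR, Chapter 3]. The ring $eHe$ is an order in $e\mathcal Qe$, so $e\mathcal Qe=K$. An invertible $(H,H')$-bimodule $B$ localizes to an invertible $(\mathcal Q,\mathcal Q')$-bimodule
$$\hat B=\mathcal Q\otimes_HB=B\otimes_{H'}\mathcal Q' .$$

**Proposition 5.1.** *(i) A nonzero two-sided ideal of $H$ meets $\mathbf C[X]$ in a large ideal.*

*(ii) If $q$ and the $t_\nu$ are multiplicatively independent, then $H$ is simple.*

*(iii) The only invertible $H$-subbimodule of $\mathcal Q$ is $H$. Hence the map $\operatorname{Pic}H\to\operatorname{Pic}\mathcal Q=\operatorname{Out}K$ is injective.*

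*Proof.* Let $I\ne0$ be an ideal, and put $J=I\cap\mathbf C[X]$. Take a nonzero $h\in I$ with the fewest terms, and let $\hat w$ occur in it. For $f\in\mathbf C[X]$, the element $hf-\hat w(f)h$ has fewer terms, so it is zero. Thus $h\in E\hat w$. Multiplying by a suitable multiple of $\hat w^{-1}$, we see that $J\ne0$.

Let $f\in J$ and $b\in Q$, and let $D_b=s_{i_1}\cdots s_{i_l}$ be a reduced word. Then
$$\Phi_{i_1}\cdots\Phi_{i_l}\,f\,\Phi_{i_l}\cdots\Phi_{i_1}=D_b(f)\prod_{\tilde\alpha\in\Lambda(D_b)}(1-t_\alpha X_{\tilde\alpha})(1-t_\alpha X_{\tilde\alpha}^{-1})\ \in J. \tag{5.1}$$
Call a positive affine root $\tilde\alpha$ *bad* at $x\in\mathbf T$ if $X_{\tilde\alpha}(x)=t_\alpha^{\pm1}$.

Let $x$ be a zero of $J$, and suppose that the vectors $\alpha$ of its bad roots lie in an open half-space. Then there is an open cone of $b$ for which $\Lambda(D_b)$ contains no bad root. By (5.1), $D_b(f)(x)=0$ for all $b\in Q$ in this cone. Independence of characters gives $f=0$, a contradiction. So at a zero of $J$ the bad roots never lie in an open half-space.

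In particular, a zero of $J$ has at least two bad roots. By nonresonance, distinct bad roots have non-proportional vectors $\alpha$. So the zeros of $J$ lie in countably many subvarieties of codimension two. This proves (i).

For (ii), choose a homomorphism $\lambda:\mathbf C^*\to\mathbf Q$ with $\lambda(q)=1$ and $\lambda(t_\nu)=0$. Given $x$, define a vector $p$ by $(c,p)=\lambda(X_c(x))$. A bad root $[\alpha,j]$ satisfies $(\alpha,p)=-j\nu_\alpha$. Since it is positive, $(\alpha,\epsilon\rho-p)>0$ for small $\epsilon>0$, where $\rho$ is the half-sum of positive roots. So $J$ has no zeros, and $I=H$.

For (iii), let $B\subset\mathcal Q$ be invertible. Then $B\cap H$ is a nonzero ideal, and $B$ is projective over $\mathbf C[X]$. By (i) and (R), $1\in B$. The same holds for $B^{-1}=\{h:hB\subset H\}$. Hence $B=H$. ∎

Now let $B$ be an invertible $(H,H')$-bimodule. We normalize it in four steps.

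*Step 1: a finite subbimodule.* The space $e\hat Be'$ is one-dimensional over both $K$ and $K'$. Take $0\ne x\in eBe'$. Since $H'$ is prime, there is $h\in B^{-1}$ with $e'hx\ne0$. Multiplication by $e'h$ identifies $e\hat Be'$ with $K'$, and $eBe'$ with a right ideal of $A'$. The left action of $K$ gives an isomorphism $K\to K'$, to which Corollary 3.4 applies.

After we twist $B$ by an element of $\langle\tau_+,\tau_-\rangle$, the degree $\deg_{(0,y')}$ is bounded on $CxC'$. So $CxC'$ lies in some $A'_r$. By Lemma 2.1, the subbimodule $\mathbf C[X]\,x\,\mathbf C[X']$ of $B$ is finitely generated on the right.

*Step 2: the torus.* Let $\Omega$ be an algebraic closure of $E'$. For an embedding $\chi:E\to\Omega$, put
$$V_\chi=H\otimes_{\mathbf C[X],\chi}\Omega .$$
This module has one-dimensional weight spaces, with weights $\chi\hat W$. It is simple over $H\otimes_{\mathbf C}\Omega$. Let $V'$ be the analogous $H'$-module for the inclusion $E'\subset\Omega$.

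The module $V=B\otimes_{H'}V'=B\otimes_{\mathbf C[X']}\Omega$ is simple. By Step 1 it contains a $\mathbf C[X]$-eigenvector. The weight $\chi$ of this vector is injective, because nonzero elements of $\mathbf C[X]$ act injectively on $B$ and $\Omega$ is flat. Hence $V\cong V_\chi$ and $n\le n'$. By symmetry $n=n'$, so $\Omega$ is also an algebraic closure of $\chi(E)$.

The equivalence commutes with twisting the $\Omega$-structure by any $\gamma\in\operatorname{Aut}(\Omega/\mathbf C)$. Therefore
$$\gamma\chi\in\chi\hat W\quad\Longleftrightarrow\quad\gamma|_{E'}\in\hat W' .$$
The group of such $\gamma$ maps onto both $\hat W$ and $\hat W'$. The image of its normal subgroup $\operatorname{Gal}(\Omega/E')$ in $\hat W$ is finite and normal. It is therefore trivial, since only translations have finitely many conjugates. So $\chi(E)\subset E'$. The same argument gives the opposite inclusion, and then $\chi\hat W\chi^{-1}=\hat W'$.

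All weights of $V$ now take values in $E'$. So $B\otimes_{H'}\mathcal E'$ is a direct sum of weight spaces of dimension one over $E'$, which $\hat W'$ permutes simply transitively. A vector $\xi$ of weight $\chi$ is thus a free generator of this right $\mathcal E'$-module.

Define $\phi:H\to\mathcal E'$ by $h\xi=\xi\phi(h)$. It extends to $\mathcal E$, and
$$\phi(h)=\chi\,h^\kappa\chi^{-1},$$
where $h\mapsto h^\kappa$ is an automorphism of $\mathcal E$ that fixes $E$ and sends $\hat w$ to $\kappa_{\hat w}\hat w$, with $\kappa_{\hat w}\in E^*$. Changing $\xi$ conjugates $\phi$ by an arbitrary element of $E'^*\hat W'$.

By Lemma 2.4, after using $\eta$, a diagram isomorphism and a change of $\xi$, we may assume that
$$R'=R,\qquad q'=q,\qquad\chi(X_c)=z(c)X_c .$$

*Step 3: the polynomial representation.* Identify $B$ with a subset of $\mathcal E$ by means of $\xi$. It is finitely generated over $H'$, and $BF=\mathcal E$. So there are nonzero $g,g'\in\mathbf C[X]$ with $gB\subset H'$ and $g'\in B$. In particular,
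$$g\,\phi(H)\,g'\subset H'. \tag{5.2}$$

Applying the operators of $B$ to $\mathbf C[X]$, we obtain a $\phi(H)$-stable fractional ideal $I$. After multiplying $\xi$ by a function, we may assume that $I$ is a large ideal of $\mathbf C[X]$. Then $\kappa_\pi$ is a unit for every $\pi\in\Pi$.

The operator $\phi(T_i)$ commutes with the elements of $I$ that are invariant under $\chi s_i\chi^{-1}$, and these elements generate a large ideal. By (R), $\phi(T_i)$ preserves $\mathbf C[X]$. Hence so does $T_i^\kappa$.

Put $p_i=(1-t_iX_{\alpha_i})\kappa_{s_i}$. From $T_i^\kappa(1)\in\mathbf C[X]$ and $s_i^2=1$ we get
$$p_i\in\mathbf C[X],\qquad p_i\equiv1-t_i\ \bmod(1-X_{\alpha_i}),\qquad p_i\,s_i(p_i)=(1-t_iX_{\alpha_i})(1-t_iX_{\alpha_i}^{-1}). \tag{5.3}$$

*Step 4: zeros and poles.* Take a regular $b\in Q\cap P_-$ and a reduced word for $D_b$. Every $s_i$ occurs in this word, because proper parabolic subgroups are finite. Repeating the word $N$ times gives a reduced word for $D_{Nb}$.

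Each $\tilde\alpha\in\Lambda(D_{Nb})$ has the form $\hat w\alpha_i$, where $\hat w$ is an initial segment of the long word and $s_i$ is the next letter. Put $p_{\tilde\alpha}=\hat w(p_i)$. Up to a constant, the coefficient of $D_{Nb}$ in $g\,\phi(T_{D_{Nb}})\,g'$ is
$$g\cdot D_{Nb}(g')\cdot\chi\Big(\prod_{\tilde\alpha\in\Lambda(D_{Nb})}\frac{p_{\tilde\alpha}}{1-X_{\tilde\alpha}}\Big). \tag{5.4}$$
By (5.2), this function satisfies Lemma 1.1 for $H'$.

Fix $\alpha>0$ and $a\in\mathbf C^*$. The binomial $1-aq_\alpha^jX_\alpha$ is coprime to $g\,D_{Nb}(g')$ as soon as $j$ and $-N(b,\alpha^\vee)-j$ are both large. We call such $j$ *middle*. When $N$ is large, the middle values cover whole periods of the word.

By (5.3), $p_{\tilde\alpha}$ vanishes only where $X_{\tilde\alpha}=t_\alpha^{\pm1}$. So for middle $j$, the function (5.4) has a pole along $z(\alpha)q_\alpha^jX_\alpha=1$. Lemma 1.1 forces $z(\alpha)\in q_\alpha^{\mathbf Z}$ for all $\alpha$. Thus $\chi$ is the product of a translation and an element of $Z$. Changing $\xi$ and twisting by $Z$, we make $\chi=\mathrm{id}$. This preserves (5.3), and (5.2) holds with new $g,g'$.

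By Lemma 1.1 again, $1-t'_\alpha q_\alpha^jX_\alpha$ divides $\prod p_{\tilde\beta}$ for middle $j$. Hence
$$t'_\nu=t_\nu^{\epsilon_\nu}q_\nu^{k_\nu},\qquad\epsilon_\nu=\pm1,\quad k_\nu\in\mathbf Z. \tag{5.5}$$
This proves the necessity in (v).

*Proof of (iv).* Let $H'=H$. Then all the twists made above belong to the group $\mathcal G$ of automorphisms of $H$ generated by $G_0$ and $\tau_\pm$.

By nonresonance, the only $p_{\tilde\beta}$ that can share a factor with $1-t_\alpha X_{\tilde\alpha}$ is $p_{\tilde\alpha}$. So $1-t_\alpha X_{\tilde\alpha}$ divides $p_{\tilde\alpha}$ for all middle $\tilde\alpha$. Since every $s_i$ occurs in each period, $1-t_iX_{\alpha_i}$ divides $p_i$ for all $i$.

By (5.3), each $\kappa_{s_i}$ is then a unit congruent to $1$ modulo $1-X_{\alpha_i}$. For $i\ge1$, it is therefore a power of $X_{\alpha_i}$. Multiplying $\xi$ by a suitable monomial, we make $\kappa_w=1$ for all $w\in W$.

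All $\kappa_{\hat w}$ are units, so Lemma 2.5 gives $\phi=\zeta\tau_+^k$. After one more twist, $B$ is an $H$-subbimodule of $\mathcal E$. By Proposition 5.1(iii), $B=H$. Thus $\mathcal G\to\operatorname{Pic}H$ is surjective, and $\operatorname{Out}H=\operatorname{Pic}H$.

By part (iii) of the Main Theorem, $\mathcal G$ also maps onto $\operatorname{Aut}A$. It remains to compare the two kernels. Suppose that an element of $\mathcal G$ is conjugation by a unit $h\in H$. Then $h$ commutes with $e$, and $he\in A^\times=\mathbf C^*$, so this element acts trivially on $A$. Conversely, an element acting trivially on $A$ is trivial in $\operatorname{Out}K$. It is therefore inner, by Proposition 5.1(iii). ∎

*End of the proof of (v).* The substitutions $t_\nu\mapsto t_\nu^{-1}$ and $t_\nu\mapsto q_\nu/t_\nu$ generate all the substitutions (5.5). They preserve multiplicative independence. Independent parameters satisfy (0.1), by Macdonald's product formula for the Poincaré polynomial [M1].

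For such parameters $H$ is simple by Proposition 5.1(ii), and hence is Morita equivalent to $A$. The first substitution is realized by the isomorphism $\iota_v$ of the algebras $H$. The second is realized by an isomorphism of the algebras $A$, by part (i) of the Main Theorem. ∎

## References

[A] V. A. Artamonov, *Valuations on quantum fields*, Comm. Algebra 29 (2001), 3889–3904.

[BEG] Yu. Berest, P. Etingof and V. Ginzburg, *Morita equivalence of Cherednik algebras*, J. Reine Angew. Math. 568 (2004), 81–98.

[BRT] Yu. Berest, A. Ramadoss and X. Tang, *The Picard group of a noncommutative algebraic torus*, J. Noncommut. Geom. 7 (2013), 335–356.

[BK] W. Borho and H. Kraft, *Über die Gelfand–Kirillov-Dimension*, Math. Ann. 220 (1976), 1–24.

[BG] C. J. B. Brookes and J. R. J. Groves, *Modules over crossed products of a division ring by an abelian group I*, J. Algebra 229 (2000), 25–54.

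[C1] I. Cherednik, *Double affine Hecke algebras and Macdonald's conjectures*, Ann. of Math. 141 (1995), 191–216.

[C2] I. Cherednik, *Macdonald's evaluation conjectures, difference Fourier transform, and applications*, arXiv:q-alg/9503006.

[C3] I. Cherednik, *Double affine Hecke algebras*, London Math. Soc. Lecture Note Ser. 319, Cambridge University Press (2005).

[E] M. H. Èl'-Huti, *Cubic surfaces of Markov type*, Math. USSR Sb. 22 (1974), 333–348.

[FO] V. Futorny and S. Ovsienko, *Galois orders in skew monoid rings*, J. Algebra 324 (2010), 598–630.

[GKV] V. Ginzburg, M. Kapranov and E. Vasserot, *Residue construction of Hecke algebras*, Adv. Math. 128 (1997), 1–19.

[G] N. Grantcharov, *Deformation theory of the double affine Hecke algebra of type $(C_n^\vee,C_n)$*, arXiv:2606.29327.

[IS] B. Ion and S. Sahi, *Double affine Hecke algebras and congruence groups*, Mem. Amer. Math. Soc. 268 (2020).

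[M1] I. G. Macdonald, *The Poincaré series of a Coxeter group*, Math. Ann. 199 (1972), 161–174.

[M2] I. G. Macdonald, *Affine Hecke algebras and orthogonal polynomials*, Cambridge Tracts in Math. 157, Cambridge University Press (2003).

[MS] J. Marché and C.-L. Simon, *Automorphisms of character varieties*, Ann. H. Lebesgue 4 (2021), 591–603.

[MR] J. C. McConnell and J. C. Robson, *Noncommutative Noetherian rings*, Grad. Stud. Math. 30, Amer. Math. Soc. (2001).

[O] A. Oblomkov, *Double affine Hecke algebras of rank 1 and affine cubic surfaces*, Int. Math. Res. Not. (2004), no. 18, 877–912.

[R] L. Richard, *Sur les endomorphismes des tores quantiques*, Comm. Algebra 30 (2002), 5283–5306.

[S] J. T. Stafford, *Endomorphisms of right ideals of the Weyl algebra*, Trans. Amer. Math. Soc. 299 (1987), 623–639.

[T] P. Terwilliger, *The universal Askey–Wilson algebra*, SIGMA 7 (2011), 069.
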